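\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\mc}{\mathcal}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\KL}[2]{D(#1\,\|\,#2)}
\newcommand{\fro}[1]{\lVert #1\rVert_{\mathrm F}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\He}{He}

\title{Entropy Bounds for Families without Weak $\Delta$-Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A \textit{weak $\Delta$-system} is a collection of sets whose pairwise intersections all have the same size. Erd\H{o}s and Szemer\'edi asked how large a family of subsets of an $n$-element set can be if no $k$ of its members form a weak $\Delta$-system. Earlier upper bounds are exponential in $n$. We prove that such a family has at most $\exp(O(kn^{11/12}\log^3 n))$ members, so the growth is subexponential for every fixed $k$. We deduce this from a bound on point sets in $\R^n$ that have small integer squared distances and contain no $k$ equidistant points. The same bound applies to codes and to subsets of grids.
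\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A collection of $k\ge 3$ distinct sets is a \textit{$\Delta$-system}, or \textit{sunflower}, if all of its pairwise intersections are equal. It is a \textit{weak $\Delta$-system} if these intersections merely have equal size. Weak $\Delta$-systems were introduced by Erd\H{o}s, Milner, and Rado \cite{EMR74}; see Kostochka \cite{K00} for a survey. Let $G(n,k)$ be the largest size of a family of subsets of $[n]=\{1,\dots,n\}$ in which no $k$ members form a weak $\Delta$-system. In 1978, Erd\H{o}s and Szemer\'edi \cite{ES78} posed the problem of estimating $G(n,k)$. In what follows, $n$ is larger than some absolute constant, all implicit constants are absolute, and logarithms are natural.

On the side of constructions, Erd\H{o}s and Szemer\'edi showed that $G(n,3)$ grows faster than every polynomial. R\"odl and Thoma \cite{RT97} obtained a lower bound that is exponential in $n^{1/5}$, and Kostochka and R\"odl \cite{KR98} improved it to
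\[
    G(n,k)\ge k^{c(n\log n)^{1/3}}
\]
for fixed $k$ and a constant $c>0$.

In the other direction, Erd\H{o}s and Szemer\'edi conjectured that $G(n,3)\le(2-\varepsilon)^n$ for some $\varepsilon>0$. Frankl and R\"odl \cite{FR87} proved this for every fixed $k$, with $\varepsilon$ depending on $k$, in their work on forbidden intersections. For $k=3$, the bound of Naslund and Sawin \cite{NS17} on sunflower-free families gives $G(n,3)\le 1.89^n$. The best upper bound known to us is due to Naslund \cite{N23}, who showed that
\[
    G(n,3)\le(1.8367\ldots+o(1))^n.
\]

These results leave open whether $G(n,k)$ grows exponentially. The analogous function for sunflowers does: the $2^{n/2}$ transversals of $n/2$ disjoint pairs contain no sunflower. We show that weak $\Delta$-systems behave differently.

\begin{thm}\label{thm:delta}
    For every $k\ge3$,
    \[
        G(n,k)\le\exp\left(O\big(kn^{11/12}\log^3n\big)\right).
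    \]
    In particular, $G(n,k)^{1/n}\to1$ for every fixed $k$.
\end{thm}

Thus, for fixed $k$, the quantity $\log G(n,k)$ lies between $n^{1/3}$ and $n^{11/12+o(1)}$. We do not determine the correct exponent, and we have no reason to believe that $11/12$ is sharp.

We obtain Theorem~\ref{thm:delta} from a geometric statement. Call a set of points \textit{equidistant} if all distances between distinct points of the set are equal. A family of sets of one size is a weak $\Delta$-system exactly when its indicator vectors are equidistant.

\begin{thm}\label{thm:main}
    Let $k\ge3$ and $1\le q\le n$. Let $V\subseteq\R^n$ be a finite set in which the squared distance between any two points is an integer that is at most $qn$. If no $k$ points of $V$ are equidistant, then
    \[
        |V|\le\exp\left(O\big(kq\,n^{11/12}\log^3n\big)\right).
    \]
\end{thm}

Our proof resembles the entropy argument that Dai, Divoux, and Kelly \cite{DDK25} use to count perfect matchings in bipartite hypergraphs, which builds on work of Radhakrishnan \cite{R97} and of Linial and Luria \cite{LL13}. There a uniformly random object is exposed gradually and at random. Its entropy is written as an integral, over the time of exposure, of the uncertainty that remains, and the integrand is bounded at each time by counting legal choices. Our proof has a similar outline, with two differences. First, we expose a random point of $V$ through Gaussian noise of decreasing strength rather than coordinate by coordinate, and we measure the remaining uncertainty by the variance. Second, at each time we work with an extremal outcome of the exposure rather than a typical one. If the remaining variance is ever large, then we can select points one after another, keeping all their distances in a short interval, without running out of legal choices. Ramsey's argument then yields $k$ equidistant points.

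The main new ingredient is Lemma~\ref{lem:window}, a local limit estimate for the inner product of two random points which survives conditioning on an event of very small probability. Related estimates are known for subsets of the sphere \cite{KR11}, for log-concave distributions \cite{JLV20}, and for pairs of subsets of the cube whose sizes multiply to at least $2^{1.01n}$ \cite{RY22}. None of these covers arbitrary sets of size $2^{o(n)}$. Several of our tools have well-known precedents. Exposure through Gaussian noise is Eldan's stochastic localization \cite{E13,EM22}, and its link with entropy and variance appears in \cite{GSV05,E20}. Passing to an extremal distribution is similar in spirit to the use of spread families by Alweiss, Lovett, Wu, and Zhang \cite{ALWZ21}. The positivity argument in Lemma~\ref{lem:window} is akin to those of Delsarte, Goethals, and Seidel \cite{DGS77} and of Kelley and Meka \cite{KM23}.

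Theorem~\ref{thm:main} also applies to larger alphabets, with either the Hamming or the Euclidean distance. For fixed $a$ and $k$, both bounds below are subexponential in $n$.

\begin{thm}\label{thm:codes}
    Let $k\ge3$, let $2\le a\le\sqrt n$, and let $\mc C\subseteq[a]^n$.
    \begin{enumerate}
        \item If no $k$ words of $\mc C$ are equidistant in the Hamming distance, then
        \[ \log|\mc C|=O\big(k(an)^{11/12}\log^3n\big). \]
        \item If no $k$ points of $\mc C$ are the vertices of a regular simplex in $\R^n$, then
        \[ \log|\mc C|=O\big(ka^2n^{11/12}\log^3n\big). \]
    \end{enumerate}
\end{thm}

Section~\ref{sec:entropy} collects the facts about entropy and Gaussian variables that we need. We prove Theorem~\ref{thm:main} in Section~\ref{sec:proofmain}, and we derive Theorems~\ref{thm:delta} and~\ref{thm:codes} from it in Section~\ref{sec:app}.

\section{The Entropy Method}\label{sec:entropy}

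We refer to Cover and Thomas \cite{CT06} for background. For probability distributions $\rho$ and $\mu$ on a finite set $V$, where the support of $\rho$ lies in that of $\mu$, the \textit{entropy} and the \textit{relative entropy} are
\[
    H(\rho)=-\sum_{x}\rho(x)\log\rho(x),\qquad \KL\rho\mu=\sum_x\rho(x)\log\frac{\rho(x)}{\mu(x)}.
\]
Relative entropy is nonnegative and vanishes only when $\rho=\mu$. This gives the following weighted form of the bound $H(\rho)\le\log|V|$.

\begin{lemma}[Gibbs Principle]\label{lem:gibbs}
    Let $Q\colon V\to\R$, let $Z=\sum_xe^{-Q(x)}$, and let $\pi=e^{-Q}/Z$. Every distribution $\rho$ on $V$ satisfies
    \[
        H(\rho)-\E_\rho Q=\log Z-\KL\rho\pi .
    \]
    Hence $\pi$ is the unique maximizer of the left side, and the maximum is $\log Z$. Moreover, for all $\rho$ and $\mu$ as above,
    \[
        \E_\rho Q\le\KL\rho\mu+\log\E_\mu e^{Q}.
    \]
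\end{lemma}

We write $\mu_U$ for $\mu$ conditioned on a set $U$. The next identity, which is immediate from the definition, records the cost of conditioning.

\begin{lemma}[Chain Rule]\label{lem:chain}
    If $\rho$ is supported on $U$, then $\KL\rho\mu=\KL\rho{\mu_U}+\log(1/\mu(U))$.
\end{lemma}

We also use three classical facts about Gaussian variables. Part (1) below is the Maurey--Pisier inequality \cite[Theorem 2.2]{P86} applied to the exponential function. Part (2) follows by expanding $f$ and $\tilde f$ in Hermite polynomials: the parts of degree $j$ contribute $\gamma^j$ times their inner product, and we apply the Cauchy--Schwarz inequality to degree $0$, to degree $1$, and to the remaining degrees together. Part (3) is Mehler's formula. See \cite{J97} for the last two.

Throughout, $g$, $g'$, and $\tilde g$ are standard Gaussian vectors in $\R^n$. We write $|\cdot|$ for the Euclidean norm, $\fro{\cdot}$ for the Frobenius norm, and $\preceq$ for the positive semidefinite order.

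\begin{lemma}[Gaussian Estimates]\label{lem:gauss}\leavevmode
    \begin{enumerate}
        \item If $F\colon\R^n\to\R$ is smooth and Lipschitz, then
        \[
            \E e^{F(g)}\cdot\E e^{-F(g)}\le\E\exp\left(\tfrac{\pi^2}{8}|\nabla F(g)|^2\right).
        \]
        \item Let $g$ and $\tilde g$ be jointly Gaussian with $\E g\tilde g^{\mathsf T}=\gamma I$, where $0\le\gamma\le1$. If $f,\tilde f\colon\R^n\to\R^n$ are smooth, bounded, and Lipschitz, then
        \[
            \E\ip{f(g)}{\tilde f(\tilde g)}\le|\E f|\,|\E\tilde f|+\gamma\fro{\E\nabla f}\fro{\E\nabla\tilde f}+\gamma^2\big(\E|f|^2\,\E|\tilde f|^2\big)^{1/2}.
        \]
        \item Let $\He_j$ be the monic Hermite polynomials for the standard Gaussian measure. For real $u,v$ and complex $\beta$ with $|\beta|<1$,
        \[
            \sum_{j\ge0}\frac{\beta^j}{j!}\He_j(u)\He_j(v)=\frac1{\sqrt{1-\beta^2}}\exp\left(\frac{2\beta uv-\beta^2(u^2+v^2)}{2(1-\beta^2)}\right),
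        \]
        and the series converges absolutely.
    \end{enumerate}
\end{lemma}

\section{Proof of the main theorem}\label{sec:proofmain}

Let $V$ be as in Theorem~\ref{thm:main}. For a distribution $\rho$ on $V$ with covariance matrix $A_\rho$, and for $t>0$, put
\[
    \Psi_t(\rho)=H(\rho)-t\tr A_\rho-\log\det(I+tA_\rho).
\]
This is a continuous function of $\rho$, so we may fix a maximizer $\mu_t$. We think of $t$ as time. The proof of Lemma~\ref{lem:stable} will show that $\mu_t$ is the conditional distribution of a uniformly random point of $V$, given a particular Gaussian observation of it with precision of order $t$. The uncertainty that remains at time $t$ is measured by
\[
    h(t)=t\tr A_{\mu_t}.
\]
Our first lemma bounds the entropy of the uniform distribution by a sum of these terms. It plays the role of the integral bound in \cite{DDK25}.

\begin{lemma}\label{lem:sum}
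    Let $t_j=2^j/(qn)$. There is an integer $J=O(\log n)$ such that
    \[
        \log|V|\le2+2\sum_{j=0}^{J-1}h(t_j).
    \]
\end{lemma}

\begin{proof}
    Let $J$ be the least nonnegative integer with $t_J\ge4\log|V|$. The open balls of radius $1/2$ around the points of $V$ are disjoint, so comparing volumes gives $|V|\le(1+2\sqrt{qn})^n$. Hence $J=O(\log n)$.

    Write $\Phi(t)=\Psi_t(\mu_t)$. Every distribution $\rho$ on $V$ has $\tr A_\rho\le qn/2$, and $\log\det(I+tA_\rho)\le t\tr A_\rho$. Taking $\rho$ uniform, we get $\Phi(t_0)\ge\log|V|-1$. Next, for every $t>0$,
    \[
        \Phi(t)-\Phi(2t)\le\Psi_t(\mu_t)-\Psi_{2t}(\mu_t)\le2h(t),
    \]
    because $\log(1+2x)-\log(1+x)\le x$ for $x\ge0$. Finally, let $m$ be the mean of $\mu_{t_J}$. At most one point of $V$ is at distance less than $1/2$ from $m$, so Lemma~\ref{lem:gibbs} gives
    \[
        \Phi(t_J)\le\log\sum_{x\in V}e^{-t_J|x-m|^2}\le\log\left(1+|V|e^{-t_J/4}\right)\le\log2.
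    \]
    The lemma follows by adding these inequalities.
\end{proof}

It remains to bound $h(t)$ for each $t$. The advantage of choosing $\mu_t$ extremally is that its first two moments cannot be moved far without a large cost in relative entropy. For a finitely supported distribution $\rho$ on $\R^n$ and $Y\sim\rho$, write $b(\rho)=\E Y$ and $M(\rho)=\E YY^{\mathsf T}$.

\begin{define}
    A finitely supported distribution $\mu$ on $\R^n$ with mean zero and covariance matrix $A$ is \textit{stable} if $A\preceq I$ and every distribution $\rho$ on the support of $\mu$ satisfies
    \[
        |b(\rho)|^2\le\KL\rho\mu\qquad\text{and}\qquad\fro{M(\rho)-A}\le10\big(\KL\rho\mu+1\big).
    \]
\end{define}

\begin{lemma}\label{lem:stable}
    If $X\sim\mu_t$, then the distribution of $\sqrt t\,(X-\E X)$ is stable.
\end{lemma}

\begin{proof}
    After translating and scaling $V$, we may assume that $t=1$ and that $\mu=\mu_t$ has mean zero. Let $A=A_\mu$, let $K=(I+A)^{-1}$, and let $Q(x)=x^{\mathsf T}(I+K)x$. Given $\rho$, write $b=b(\rho)$, and let $e_1,\dots,e_n$ be the eigenvalues of $K^{1/2}(A_\rho-A)K^{1/2}$. Adding $I$ to this matrix gives $K^{1/2}(I+A_\rho)K^{1/2}$. Hence $e_i>-1$ for all $i$, and
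    \[
        \log\det(I+A_\rho)=\log\det(I+A)+\sum_i\log(1+e_i),\qquad\sum_ie_i=\tr\big(K(A_\rho-A)\big).
    \]
    Since $A_\rho=M(\rho)-bb^{\mathsf T}$, it follows that
    \[
        \Psi_1(\rho)=H(\rho)-\E_\rho Q+c+\Gamma(\rho),\qquad\Gamma(\rho)=b^{\mathsf T}(I+K)b+\sum_i\big(e_i-\log(1+e_i)\big),
    \]
    where $c=\tr(KA)-\log\det(I+A)$ does not depend on $\rho$.

    Now $\Gamma\ge0$ and $\Gamma(\mu)=0$. As $\mu$ maximizes $\Psi_1$, it therefore also maximizes $H(\rho)-\E_\rho Q$. By Lemma~\ref{lem:gibbs}, $\mu$ is proportional to $e^{-Q}$, and $\Psi_1(\rho)-\Psi_1(\mu)=\Gamma(\rho)-D$, where $D=\KL\rho\mu$. Thus $\Gamma(\rho)\le D$. Using $x-\log(1+x)\ge\frac14\min(x^2,|x|)$ for $x>-1$, we obtain
    \begin{equation}\label{eq:gamma}
        |b|^2+\frac14\sum_{e_i\le1}e_i^2+\frac14\sum_{e_i>1}e_i\le D.
    \end{equation}
    In particular, $|b|^2\le D$.

    Let $v$ be a unit eigenvector of $A$ with eigenvalue $\alpha$. For small $\varepsilon>0$, the distribution $\rho(x)=(1+\varepsilon\ip vx)\mu(x)$ has $b=\varepsilon\alpha v$. It also has $D\le\varepsilon^2\alpha$, since $\log(1+x)\le x$. So $\alpha^2\le\alpha$, and hence $A\preceq I$.

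    Returning to a general $\rho$, we now have $K^{-1}\preceq2I$. Therefore \eqref{eq:gamma} gives
    \[
        \fro{M(\rho)-A}\le|b|^2+2\Big(\sum_{e_i\le1}e_i^2\Big)^{1/2}+2\sum_{e_i>1}e_i\le4\sqrt D+8D\le10(D+1).\qedhere
    \]
\end{proof}

In the next four lemmas, $\mu$ is a stable distribution on $\R^n$ with covariance matrix $A$, and we assume that
\[
    h:=\tr A\ge n^{11/12}\log^2n.
\]
We set
\[
    \sigma=\fro A,\qquad\kappa=\frac\sigma{\log n},\qquad w=\frac{\sigma}{n^{1/12}}.
\]
The inner product of two independent samples from $\mu$ has variance $\sigma^2$. We will show that it lands in $[-w,w]$ with probability of order at least $w/\sigma$, even after we condition both samples on a set of measure $e^{-\kappa}$. Since $0\preceq A\preceq I$, we have
\begin{equation}\label{eq:sizes}
    n^{5/12}\log^2n\le\frac h{\sqrt n}\le\sigma\le\sqrt h\le\sqrt n.
\end{equation}
We begin by discarding some bad points.

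\begin{lemma}\label{lem:shell}
    There are a number $r$ and a subset $T$ of the support of $\mu$, with $\mu(T)\ge n^{-2}$, such that every $y\in T$ satisfies
    \[
        |y|^2\le4h,\qquad|y^{\mathsf T}Ay-\sigma^2|\le100\sigma,\qquad r\le|y|^2\le r+1.
    \]
\end{lemma}

\begin{proof}
    By Markov's inequality, the first condition fails with probability at most $1/4$. Suppose that the event $y^{\mathsf T}Ay-\sigma^2>100\sigma$ has probability at least $1/10$, and let $\rho$ be $\mu$ conditioned on it. Then stability gives
    \[
        100\sigma<\tr\big(A(M(\rho)-A)\big)\le10(\log10+1)\sigma,
    \]
    which is false. The lower tail is handled in the same way. So the first two conditions hold with probability at least $1/2$. Now cover $[0,4h]$ by at most $5n$ unit intervals and keep the most likely one.
\end{proof}

Fix a set $U\subseteq T$ with $\mu(U)\ge e^{-\kappa}$, and let $\nu=\mu_U$. We study $\nu$ by running a second exposure. For $s>0$ and $z\in\R^n$, define
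\[
    Z_s(z)=\sum_y\nu(y)e^{\ip zy-s|y|^2/2},\qquad\nu_{s,z}(y)=\frac{\nu(y)e^{\ip zy-s|y|^2/2}}{Z_s(z)},\qquad f_s(z)=b(\nu_{s,z}).
\]
Thus $\nu_{s,z}$ is the distribution of $Y\sim\nu$ given that $sY+\sqrt s\,g=z$. We have $f_s=\nabla\log Z_s$, and $\nabla f_s(z)$ is the covariance matrix of $\nu_{s,z}$. We run this exposure up to time
\[
    s_0=\sqrt{\kappa/h},
\]
which is $o(1)$ by \eqref{eq:sizes}.

\begin{lemma}\label{lem:exposure}
    Let $0<s\le s_0$ and $|u|\le4s\sqrt h$, and put $z=u+\sqrt s\,g$. Then
    \[
        \E|f_s(z)|^2=O(s_0h),\qquad|\E f_s(z)|^2=O(\kappa),\qquad\fro{\E\nabla f_s(z)}\le\sigma+O(\kappa).
    \]
\end{lemma}

\begin{proof}
    Let $m=b(\nu)$. By stability, $|m|^2\le\KL\nu\mu\le\kappa$.

    We first bound $f_s$ at an arbitrary point $x\in\R^n$. Write $D'=\KL{\nu_{s,x}}\nu$. Jensen's inequality gives $Z_s(x)\ge e^{\ip xm-s(r+1)/2}$, so $\nu_{s,x}(y)\le\nu(y)e^{\ip x{y-m}+1}$ for all $y\in U$. Combining this with Lemma~\ref{lem:gibbs}, we get
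    \[
        2D'\le2+2\ip x{f_s(x)-m}\le2+D'+\log\E_\nu e^{2\ip x{Y-m}}.
    \]
    By stability and Lemma~\ref{lem:chain}, $|f_s(x)|^2\le\kappa+D'$. Therefore
    \[
        e^{|f_s(x)|^2}\le e^{\kappa+2}\,\E_\nu e^{2\ip x{Y-m}}.
    \]
    Now take $x=v+\sqrt s\,g$, where $|v|\le6s\sqrt h$, and average over $g$. Since $|Y-m|\le4\sqrt h$ and $s_0h=\sqrt{\kappa h}\ge\kappa\ge1$, we obtain
    \begin{equation}\label{eq:expmoment}
        \E\exp\left(|f_s(v+\sqrt s\,g)|^2\right)\le\exp(\kappa+2+48sh+32sh)=\exp(O(s_0h)).
    \end{equation}
    The first assertion follows by Jensen's inequality.

    For the other two, consider the averaged distribution $\rho=\E\,\nu_{s,z}$. Fix $y\in U$ and put $v=u+sy$, so that $|v|\le6s\sqrt h\le6\sqrt\kappa$. Shifting $g$ by $\sqrt s\,y$ shows that
    \begin{equation}\label{eq:shift}
        \rho(y)=\nu(y)\,e^{\ip uy}\,\E\frac1{Z_s(v+\sqrt s\,g)}.
    \end{equation}
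    Apply Lemma~\ref{lem:gauss}(1) to $F(g)=\log Z_s(v+\sqrt s\,g)$, whose gradient is $\sqrt s\,f_s(v+\sqrt s\,g)$. As $\pi^2s/8\le1$, Jensen's inequality and \eqref{eq:expmoment} give
    \[
        \E Z_s(v+\sqrt s\,g)\cdot\E\frac1{Z_s(v+\sqrt s\,g)}\le\exp(O(s\,s_0h))\le\exp(O(\kappa)).
    \]
    The first factor equals $\E_\nu e^{\ip vY}$, which is at least $e^{\ip vm}\ge e^{-6\kappa}$. Substituting into \eqref{eq:shift} and using $\nu\le e^\kappa\mu$, we find that $\rho(y)\le\mu(y)\exp(\ip uy+O(\kappa))$. Hence, by stability and the bound $|u|\le4\sqrt\kappa$,
    \[
        \KL\rho\mu\le\ip u{b(\rho)}+O(\kappa)\le4\sqrt{\kappa\KL\rho\mu}+O(\kappa).
    \]
    It follows that $\KL\rho\mu=O(\kappa)$.

    Finally, $\E f_s(z)=b(\rho)$ and $0\preceq\E\nabla f_s(z)\preceq M(\rho)$. The Frobenius norm is monotone on positive semidefinite matrices, so both remaining assertions follow from stability.
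\end{proof}

Let $W$ be the inner product of two independent samples from $\nu$. The next lemma bounds the moment generating function of $W$ by essentially that of a Gaussian with variance $\sigma^2$. The leading constant $1/2$ will be important. To obtain it, we compare the exposure at two very different times.

\begin{lemma}\label{lem:laplace}
    For $0\le\theta\le4/w$,
    \[
        \psi(\theta):=\log\E e^{\theta W}\le\frac{\theta^2\sigma^2}2+O\left(\frac{\theta^2\sigma^2+\theta\sigma}{\log n}\right).
    \]
\end{lemma}

\begin{proof}
    Let $s=s_0$ and fix $0<\theta\le4/w$. Using $\sigma\ge h/\sqrt n$ and the lower bound on $h$, we have
    \begin{equation}\label{eq:scales}
        \frac{\theta h}{s\sigma^2}\le\frac{4n^{1/12}h^{3/2}\sqrt{\log n}}{\sigma^{7/2}}\le\frac{4n^{11/6}\sqrt{\log n}}{h^2}\le\frac4{\log^3n}.
    \end{equation}
    Since $\sigma^2\le h$, this implies that $\theta<s$.

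    Choose a pair $(Y,Y')$ with probability proportional to $\nu(y)\nu(y')e^{\theta\ip y{y'}}$, so that $\psi'(\theta)=\E\ip Y{Y'}$. With $g$ and $g'$ independent of each other and of this pair, put
    \[
        z=\theta(Y+Y')+\sqrt\theta\,g,\qquad\tilde z=z+(s-\theta)Y+\sqrt{s-\theta}\,g'.
    \]
    Expanding the squares in the Gaussian densities, we see that the joint density of $(Y,Y',z,\tilde z)$ is a function of $(z,\tilde z)$ multiplied by
    \[
        \nu(y)e^{\ip{\tilde z}y-s|y|^2/2}\cdot\nu(y')e^{\ip z{y'}-\theta|y'|^2/2}.
    \]
    So, given $(z,\tilde z)$, the points $Y$ and $Y'$ are independent with distributions $\nu_{s,\tilde z}$ and $\nu_{\theta,z}$. Similarly, given $z$ alone, they are independent and both have distribution $\nu_{\theta,z}$. Therefore
    \begin{equation}\label{eq:twoways}
        \psi'(\theta)=\E\ip{f_\theta(z)}{f_s(\tilde z)}=\E|f_\theta(z)|^2.
    \end{equation}

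    Now condition on $(Y,Y')$ instead. Then $z=u+\sqrt\theta\,g$ and $\tilde z=\tilde u+\sqrt s\,\tilde g$, where
    \[
        u=\theta(Y+Y'),\qquad\tilde u=sY+\theta Y',\qquad\tilde g=\frac{\sqrt\theta\,g+\sqrt{s-\theta}\,g'}{\sqrt s}.
    \]
    We have $|u|\le4\theta\sqrt h$ and $|\tilde u|\le4s\sqrt h$, so Lemma~\ref{lem:exposure} applies at both times $\theta$ and $s$. Apply Lemma~\ref{lem:gauss}(2), with $\gamma=\sqrt{\theta/s}$, to the functions $g\mapsto f_\theta(u+\sqrt\theta\,g)$ and $\tilde g\mapsto f_s(\tilde u+\sqrt s\,\tilde g)$. Their gradients carry the factors $\sqrt\theta$ and $\sqrt s$, and $\gamma\sqrt{\theta s}=\theta$. Hence
    \[
        \E\big[\ip{f_\theta(z)}{f_s(\tilde z)}\bigm|Y,Y'\big]\le O(\kappa)+\theta\big(\sigma+O(\kappa)\big)^2+\frac\theta s\,O\big(\sqrt{sh}\big)\,\E\big[|f_\theta(z)|^2\bigm|Y,Y'\big]^{1/2}.
    \]
    Averaging over $(Y,Y')$, and using Jensen's inequality and \eqref{eq:twoways}, we get
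    \[
        \psi'(\theta)\le\theta\sigma^2+O\left(\frac{\theta\sigma^2+\sigma}{\log n}\right)+O\left(\theta\sqrt{h/s}\right)\sqrt{\psi'(\theta)}.
    \]
    By the AM--GM inequality and \eqref{eq:scales}, the last term is at most
    \[
        \frac{\psi'(\theta)}{\log n}+O\left(\frac{\theta^2h\log n}s\right)\le\frac{\psi'(\theta)}{\log n}+O\left(\frac{\theta\sigma^2}{\log n}\right).
    \]
    Thus $\psi'(\theta)\le\theta\sigma^2+O((\theta\sigma^2+\sigma)/\log n)$. Integrating from $\psi(0)=0$ completes the proof.
\end{proof}

An upper bound on the moment generating function usually says nothing about short intervals. Here it does, because $W$ is the inner product of two independent samples from the same distribution, and this makes a certain power series have nonnegative coefficients.

\begin{lemma}\label{lem:window}
    We have $\PP[\,|W|\le w\,]\ge w/(10\sigma)$.
\end{lemma}

\begin{proof}
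    Choose orthonormal coordinates in which $A$ is diagonal, with entries $\alpha_l\in[0,1]$. Coordinates with $\alpha_l=0$ vanish on the support of $\mu$, and we omit them. For complex $\zeta$ with $|\zeta|<1$, define
    \[
        R_\zeta(y,y')=\prod_l\sum_{j\ge0}\frac{(\zeta\alpha_l)^j}{j!}\He_j\left(\frac{y_l}{\sqrt{\alpha_l}}\right)\He_j\left(\frac{y'_l}{\sqrt{\alpha_l}}\right),\qquad\Xi(\zeta)=\E R_\zeta(Y,Y'),
    \]
    where $Y$ and $Y'$ are now independent samples from $\nu$. When we expand the product, each term of $\Xi(\zeta)$ is a power of $\zeta$ times a positive number times the square of a real expectation. So $\Xi$ is a power series with nonnegative coefficients and constant term $1$. In particular,
    \begin{equation}\label{eq:positive}
        |\Xi(i\theta)-1|\le\Xi(\theta)-1\qquad\text{for }0\le\theta<1.
    \end{equation}

    Let $|\zeta|\le4/w$, which is $o(1)$, and let $y,y'\in T$. By Lemma~\ref{lem:gauss}(3), $R_\zeta(y,y')$ is the exponential of
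    \begin{align*}
        &\sum_l\left(-\frac12\log(1-\zeta^2\alpha_l^2)+\frac{2\zeta y_ly'_l-\zeta^2\alpha_l(y_l^2+y_l'^{\,2})}{2(1-\zeta^2\alpha_l^2)}\right)\\
        &\qquad=\frac{\zeta^2\sigma^2}2+\zeta\ip y{y'}-\frac{\zeta^2}2\big(y^{\mathsf T}Ay+y'^{\mathsf T}Ay'\big)+O\Big(|\zeta|^3\big(\sigma^2+y^{\mathsf T}Ay+y'^{\mathsf T}Ay'\big)\Big)\\
        &\qquad=\zeta\ip y{y'}-\frac{\zeta^2\sigma^2}2+O\big(|\zeta|^2\sigma+|\zeta|^3\sigma^2\big),
    \end{align*}
    where the last step uses Lemma~\ref{lem:shell}. The error term is $O(n^{1/4}/\sigma)$, which is $O(n^{-1/6})$ by \eqref{eq:sizes}.

    Let $0\le\theta\le4/w$. Taking $\zeta=i\theta$ gives
    \[
        \E e^{i\theta W}=e^{-\theta^2\sigma^2/2}\,\Xi(i\theta)+O(n^{-1/6}).
    \]
    Taking $\zeta=\theta$ and applying Lemma~\ref{lem:laplace} gives
    \[
        \Xi(\theta)\le\exp\left(O\left(\frac{1+\theta^2\sigma^2}{\log n}\right)\right).
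    \]
    We combine these two estimates with \eqref{eq:positive} and the inequality $e^x-1\le xe^x$. The result, which extends to negative $\theta$ by complex conjugation, is
    \begin{equation}\label{eq:charfn}
        \E e^{i\theta W}=e^{-\theta^2\sigma^2/2}+O\left(\frac{e^{-\theta^2\sigma^2/4}}{\log n}+n^{-1/6}\right)\qquad\text{for }|\theta|\le\frac4w.
    \end{equation}

    To finish, let $\chi(x)=(1-x^2)(\sin x/x)^4$. This function is integrable, and it is at most the indicator function of $[-1,1]$. Its Fourier transform $\hat\chi(\xi)=\int\chi(x)e^{-i\xi x}\,\mathrm dx$ is continuous and is supported on $[-4,4]$, and $\hat\chi(0)=\frac{2\pi}3-\frac\pi2=\frac\pi6$. By Fourier inversion and \eqref{eq:charfn},
    \begin{align*}
        \PP[\,|W|\le w\,]\ge\E\chi(W/w)&=\frac w{2\pi}\int_{-4/w}^{4/w}\hat\chi(w\theta)\,\E e^{i\theta W}\,\mathrm d\theta\\
        &=\frac w{2\pi\sigma}\left(\int_{\R}\hat\chi\big(n^{-1/12}\tau\big)e^{-\tau^2/2}\,\mathrm d\tau+O\left(\frac1{\log n}+n^{-1/12}\right)\right).
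    \end{align*}
    By dominated convergence, the right side is $\big(\sqrt{2\pi}/12+o(1)\big)w/\sigma$, which exceeds $w/(10\sigma)$.
\end{proof}

We are ready to prove Theorem~\ref{thm:main}. The last step is the standard argument for multicolor Ramsey numbers \cite{GG55}, with distances as colors.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
    By Lemma~\ref{lem:sum}, it suffices to show that $h(t)<7kq\,n^{11/12}\log^2n$ for every $t>0$. Suppose that this fails for some $t$. Let $X\sim\mu_t$, and let $\mu$ be the distribution of $\sqrt t\,(X-\E X)$. By Lemma~\ref{lem:stable}, $\mu$ is stable, and the trace of its covariance matrix is $h=h(t)$. So Lemmas~\ref{lem:shell} and~\ref{lem:window} apply, and we use their notation. We will find $k$ equidistant points in $T$. This is a contradiction, since $T$ is similar to a subset of $V$.

    Call a pair $y,y'\in T$ \textit{balanced} if $|\ip y{y'}|\le w$. The two points of a balanced pair are distinct, because $|y|^2\ge y^{\mathsf T}Ay\ge\sigma^2-100\sigma>w$. Their squared distance is a multiple of $t$, and it lies in the interval $[2r-2w,\,2r+2+2w]$, whose length is at most $6w$. Moreover, $h\le tqn$ and $h\le n$. So the number of distances that occur among balanced pairs is at most
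    \[
        1+\frac{6w}t\le\frac{7wqn}h.
    \]
    Let $N=\lfloor7wqn/h\rfloor$, which is positive. Our assumption on $h$ gives
    \begin{equation}\label{eq:budget}
        kN\le\frac\sigma{\log^2n}=\frac\kappa{\log n},
    \end{equation}
    and in particular $N\le\sqrt n$.

    Let $\ell=(k-2)N+1$ and $U_0=T$. For $i=1,\dots,\ell$, we choose a point $y_i\in U_{i-1}$, a distance $d_i$, and a set $U_i\subseteq U_{i-1}$ of legal choices for the later points, such that
    \begin{itemize}
        \item each $y\in U_i$ forms a balanced pair with $y_i$ and is at distance $d_i$ from it, and
        \item $\mu(U_i)\ge n^{-2-i}$.
    \end{itemize}
    Suppose that $U=U_{i-1}$ has been chosen. Since $i+1\le kN$, inequality \eqref{eq:budget} gives $\mu(U)\ge n^{-kN}\ge e^{-\kappa}$. By Lemma~\ref{lem:window} and averaging, there is a point $y_i\in U$ such that the points forming a balanced pair with $y_i$ have $\mu_U$-measure at least $w/(10\sigma)$. They lie at no more than $N$ distances from $y_i$. For one such distance $d_i$, they therefore form a set $U_i$ with
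    \[
        \mu_U(U_i)\ge\frac w{10\sigma N}\ge\frac1n,
    \]
    as required.

    The sequence $d_1,\dots,d_\ell$ takes at most $N$ values, so some value occurs $k-1$ times. The corresponding points $y_i$, together with any point of $U_\ell$, are $k$ equidistant points.
\end{proof}

\section{Applications}\label{sec:app}

Both applications come from placing the objects in Euclidean space so that Theorem~\ref{thm:main} applies.

\subsection{Families without weak $\Delta$-systems}

\begin{proof}[Proof of Theorem~\ref{thm:delta}]
    Let $\mc F$ be a family of subsets of $[n]$ in which no $k$ members form a weak $\Delta$-system. There is an integer $p$ such that at least $|\mc F|/(n+1)$ members have size $p$. Let $V\subseteq\{0,1\}^n$ be the set of their indicator vectors. The squared distance between the indicator vectors of two such sets $S$ and $S'$ is $2p-2|S\cap S'|$, which is an integer that is at most $n$. So $k$ equidistant points of $V$ would give a weak $\Delta$-system in $\mc F$. Theorem~\ref{thm:main} with $q=1$ now yields
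    \[
        |\mc F|\le(n+1)|V|\le\exp\left(O\big(kn^{11/12}\log^3n\big)\right).\qedhere
    \]
\end{proof}

Erd\H{o}s, Milner, and Rado \cite{EMR74} conjectured that a family of $p$-element sets with no weak $\Delta$-system of size $3$ has at most $C^p$ members, for an absolute constant $C$. Theorem~\ref{thm:delta} gives the stronger bound $e^{o(p)}$ when the ground set has at most $p^{12/11}/\log^4p$ elements. Our argument does not treat arbitrary ground sets, since \eqref{eq:sizes} depends on the dimension.

\subsection{Equidistant points in codes and grids}

\begin{proof}[Proof of Theorem~\ref{thm:codes}]
    For (1), map each word $x\in[a]^n$ to the indicator vector of the set $\{(j,x_j):j\in[n]\}\subseteq[n]\times[a]$. Words at Hamming distance $d$ are mapped to points of $\R^{an}$ at squared distance $2d\le an$. The bound follows from Theorem~\ref{thm:main} in dimension $an$ with $q=1$, since $\log(an)=O(\log n)$.

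    For (2), the squared distances in $[a]^n$ are integers that are at most $a^2n$, and $k$ equidistant points are the vertices of a regular simplex. So Theorem~\ref{thm:main} applies to $\mc C$ with $q=a^2\le n$.
\end{proof}

\end{document}
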